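# On the second main term for symmetric matrices of given determinant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using periods of degenerate Eisenstein series over orthogonal groups, we determine the true size of the remainder in the smoothed Duke–Rudnick–Sarnak count of integral symmetric $n\times n$ matrices of given determinant, for all $n\ge 5$. The main term has order $T^{n(n-1)/2}$. We show that it is followed by an explicit second term, smaller by the factor $T^{1-n/2}$, which comes from the isotropic vectors of the dual form.

## 1. Introduction and main results

Let $n\ge5$, $G=\mathrm{SL}_n(\mathbb R)$ and $\Gamma=\mathrm{SL}_n(\mathbb Z)$. Let $V$ be the space of real symmetric $n\times n$ matrices, with the action $g\cdot A=gAg^t$. Vectors are rows, and $A[v]=vAv^t$. Fix an integral $Q\in V$ of determinant $D\neq0$ and signature $(p,q)$, and let $H=\mathrm{SO}(Q)\subset G$ be its stabilizer. For $w\in C_c^\infty(V)$, we define the counting function
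$$N_Q(w,T)=\sum_{A\in\Gamma\cdot Q}w(A/T).$$

The orbit $G\cdot Q$ is an affine symmetric space of rank $n-1$. By Duke–Rudnick–Sarnak [DRS] and Eskin–McMullen [EM], the count has a main term of order $T^d$, where $d=n(n-1)/2$. A basic problem left open by these works is to find the order of the remainder. In this paper we solve this problem for smooth weights by exhibiting the next term.

### 1.1. The main results

Let $\mathcal X=\Gamma\backslash G$ be the space of unimodular lattices, let $x_0=\mathbb Z^n$, and let $[H]=x_0H$. Both $\mathcal X$ and $[H]$ carry invariant probability measures. The statement involves the following objects.

* For $\lambda$ of the same sign as $D$, let $\nu_\lambda$ be the Leray measure $dB/d(\det B)$ on the matrices of signature $(p,q)$ and determinant $\lambda$. Put $\nu_0=\lim_{\lambda\to0}\nu_\lambda$.
* Let $\mathfrak m_Q>0$ be the density of the orbit, defined by $\int_{\mathcal X}\sum_{A\in\Gamma\cdot Q}f(g^{-1}\cdot A)\,dg=\mathfrak m_Q\,\nu_D(f)$.
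* Let $\kappa_Q$ be the mean density of $Q^{-1}$-isotropic vectors in the duals of the lattices in $[H]$; see (2.5). It is positive if $Q$ is indefinite and zero otherwise.
* With $e(y)=e^{2\pi iy}$ and $\omega(u)=|2u|^{n/2-2}e\big(\operatorname{sgn}(u)(p-q)/8\big)$, put
$$h_{w,\lambda}(v)=\int_{\mathbb R}\omega(u)\int w(B)\,e(-uB[v])\,d\nu_\lambda(B)\,du,\qquad h_w=h_{w,0}.$$
These are smooth even functions on $\mathbb R^n\smallsetminus0$, homogeneous of degree $2-n$ (Lemma 2.4).
* For such a function $h$, let $Z(h)$ be the Epstein zeta value
$$Z(h)=\lim_{R\to\infty}\Big(\sum_{v\in\mathbb Z^n\ \mathrm{primitive}}h(v)\chi(v/R)-\frac1{\zeta(n)}\int h(v)\chi(v/R)\,dv\Big),$$
where $\chi\in C_c^\infty(\mathbb R^n)$ equals $1$ near $0$.

**Theorem 1.1.** *There is $\delta=\delta(n)>0$ such that, for all $Q$ and $w$,*
$$N_Q(w,T)=\mathfrak m_Q\,\nu_0(w)\,T^d+\frac{\mathfrak m_Q\,\kappa_Q\,|D|^{1/2}\,\zeta(n)}{2\,\zeta(2)}\,Z(h_w)\,T^{d-\frac n2+1}+O_{Q,w}\big(T^{d-\frac n2+1-\delta}\big).$$

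Theorem 1.1 will be proved in Sections 3–5. The integral symmetric matrices of determinant $D$ form finitely many $\Gamma$-orbits, so it also gives an expansion of the full count.

**Theorem 1.2.** *If $Q$ is indefinite, the second term in Theorem 1.1 is nonzero for some $w$. Moreover, for every integer $D\neq0$,*
$$\sum_{A\in V(\mathbb Z),\ \det A=D}w(A/T)=c_0(w)\,T^d+c_1(w)\,T^{d-\frac n2+1}+O\big(T^{d-\frac n2+1-\delta}\big),$$
*where the linear form $c_1$ is nonzero. In particular, $d-\frac n2+1$ is the best possible exponent for the remainder.*

Theorem 1.2 will be proved in Section 6.

**Remark 1.3.** Borovoi–Rudnick [BR] expressed the leading constant in terms of local densities. Benoist–Oh [BO] and Gorodnik–Nevo [GN] obtained power savings on general affine symmetric varieties, without identifying a second term. For quadrics, finer results come from the circle method [HB], and Getz [G] found secondary terms for the zeros of a quadratic form. To our knowledge, the order of the remainder in the present problem was not known for any $n\ge5$.

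**Remark 1.4.** We make no claim about sharp cutoffs or about $n=3,4$, and we have not optimized $\delta$. For a single definite class the second term vanishes, and we only obtain an upper bound for the remainder.

### 1.2. Organization of the paper and remarks on the proofs

As in [DRS], we reduce the count to periods of test functions over translates of $[H]$. We split a test function into a constant, a wave packet of Eisenstein series of type $(n-1,1)$, and a remaining part.

The $H$-period of such an Eisenstein series is essentially Siegel's zeta function of $Q$ [S]. It has a pole coming from the closed $H$-orbit of isotropic lines, and this pole produces the second term. The principle that a closed orbit gives the residue of a period is familiar from Jacquet–Rallis [JR].

The difficulty with the remaining part is that, for isotropic $Q$, the thickened measure of $[H]$ is not square integrable. We combine a spectral bound with pointwise estimates in the cusp. Here we use the wavefront lemma of [EM] and a splitting of the flow due to Kleinbock–Margulis [KM].

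Section 2 contains the preliminaries. In Section 3 we reduce Theorem 1.1 to two propositions, which are proved in Sections 4 and 5. Section 6 treats nonvanishing, and the Appendix proves an archimedean lemma.

## 2. Siegel transforms and the spectral decomposition

### 2.1. General notations

The letters $C,c$ denote positive constants depending only on $n$, which may change from line to line. Implied constants may also depend on $Q$, on $w$ and on fixed compact supports. We write $R(g)$ for right translation, and Haar measure on $G$ is compatible with the measure on $\mathcal X$. A lattice $x$ has dual $x^*$ and successive minima $\ell_1(x)\le\dots\le\ell_n(x)$.

Every $A\in G\cdot Q$ can be written as
$$A=g^{-1}\cdot Q,\qquad g=g_0\,a^{-1}k.\tag{2.1}$$
Here $k\in \mathrm{SO}(n)$, $a=\operatorname{diag}(a_1,\dots,a_n)\in G$ with $a_1\ge\dots\ge a_n>0$, and $g_0$ lies in a fixed finite set of elements for which $g_0^{-1}\cdot Q$ is diagonal with entries $\pm|D|^{1/n}$. We put
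$$\tau=\tau(A)=a_1,\qquad \Delta=\Delta(A)=\tau^{n-1}a_n=\prod_{i<n}\tau/a_i\ \ge1.$$

Given $M\geq 1$ and small $\eta>0$, there is a real function $\psi_\eta\in C_c^\infty(G)$ of integral $1$, supported within distance $O(\eta)$ of the identity, such that
$$\|\psi_\eta\|_{C^j}\ll_{j,M}\eta^{-\dim G-j},\qquad \int\psi_\eta u=u(1)+O_M\big(\eta^M\|u\|_{C^M}\big).\tag{2.2}$$
The last norm is taken on a fixed neighbourhood of $1$. To construct $\psi_\eta$, rescale a bump function on the Lie algebra whose moments of orders $1,\dots,M-1$ vanish, and divide by the Jacobian of $\exp$.

### 2.2. The Siegel transform

For a bounded, compactly supported function $F$ on $\mathbb R^n$, put
$$SF(x)=\sum_{v\in x\ \mathrm{primitive}}F(v)-\frac1{\zeta(n)}\int F,\qquad S_0F(x)=\sum_{0\ne v\in x}F(v)-\int F.$$
Rogers' formula [R] says that $SF$ has mean zero and that $\|SF\|_2^2=\frac2{\zeta(n)}\|F\|_2^2$ for even $F$. Hence the image $\mathcal L_1$ of $L^2_{\rm even}(\mathbb R^n)$ is closed, and there is a $G$-invariant orthogonal decomposition
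$$L^2(\mathcal X)=\mathbb C\oplus\mathcal L_1\oplus\mathcal L_2.$$

From now on $\chi$ denotes a smooth function supported in $\frac12\le|v|\le2$. We write $\chi_R=\chi(\cdot/R)$ and $\|\chi\|=\|\chi\|_{C^{2n}}$. Möbius inversion and Poisson summation give
$$S\chi_R=\sum_{j\ge1}\mu(j)\,S_0\chi_{R/j},\qquad S_0\chi_R(x)=R^n\sum_{0\ne\xi\in x^*}\widehat\chi(R\xi).\tag{2.3}$$
On a compact subset of $\mathcal X$ we therefore have $S_0\chi_R\ll\|\chi\|\min(R^n,1)$ and $S\chi_R\ll\|\chi\|\min(R^n,R)$.

For smooth $F$ on $\mathbb R^n\smallsetminus0$, define
$$[F]_\sigma=\sup_{v,\ |\alpha|\le2n}|v|^{\sigma+|\alpha|}\,|\partial^\alpha F(v)|.$$
A dyadic partition of unity writes $F$ as a sum of pieces $\chi_R$, for $R\in2^{\mathbb Z}$, where $\chi$ depends on $R$ and $\|\chi\|\ll R^{-\sigma}[F]_\sigma$. If $[F]_\sigma<\infty$ for some $1<\sigma<n$, we define $SF$ by summing over the pieces. The series converges locally uniformly and does not depend on the partition. This definition is $G$-equivariant, and it agrees with the previous one for $F\in L^2$. In particular, $Z(h)=Sh(x_0)$.

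**Lemma 2.1.** *Let $\phi\in C_c^\infty(\mathcal X)$. Its projection to $\mathcal L_1$ is $SF_\phi$, where the even function $F_\phi$ is determined by*
$$\int F_\phi F=\frac{\zeta(n)}2\int_{\mathcal X}\phi\cdot SF\qquad(F\in C_c^\infty(\mathbb R^n\smallsetminus0)).$$
*The map $\phi\mapsto F_\phi$ is $G$-equivariant. There is $j=j(n)$ such that $[F_\phi]_\sigma\ll\|\phi\|_{C^j}$ for $0\le\sigma\le n-1$.*

*Proof.* The first two assertions follow from Rogers' formula. Write $\phi$ as the periodization of some $\psi\in C_c^\infty(G)$. Let $K(u,v)\,dv$ be the image of $\psi(g)\,dg$ under $g\mapsto ug$. The kernel $K$ is smooth, homogeneous of degree $-n$ in $(u,v)$, and supported where $|u|\asymp|v|$. We have
$$F_\phi(v)=\tfrac{\zeta(n)}2\,S\big(K(\cdot,v)\big)(x_0).$$
The bound after (2.3) gives $F_\phi(v)\ll\|\phi\|_{C^j}\,|v|^{-n}\min(|v|^n,|v|)$. Derivatives are bounded by equivariance, since the vector fields coming from $\operatorname{Lie}G$ are scale invariant and span every tangent space. ∎

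### 2.3. Decay of matrix coefficients on $\mathcal L_2$

**Proposition 2.2.** *For smooth vectors $f_1,f_2\in\mathcal L_2$, for $a$ as in (2.1), and for $\varepsilon>0$,*
$$\langle R(a^{-1})f_1,f_2\rangle\ll_\varepsilon(a_n/a_1)^{1-\varepsilon}\,\mathcal S(f_1)\,\mathcal S(f_2),$$
*where $\mathcal S$ is an $L^2$-Sobolev norm of fixed order.*

*Proof.* Identify $\mathcal X$ with $\mathrm{GL}_n(\mathbb Q)\mathbb R_{>0}\backslash \mathrm{GL}_n(\mathbb A)/\mathrm{GL}_n(\widehat{\mathbb Z})$. By Langlands [L] and Mœglin–Waldspurger [MW], $L^2(\mathcal X)$ is a direct integral of representations unitarily induced from products of Speh representations $\mathrm{Speh}(\pi_i,m_i)$. Here $\pi_i$ is unitary cuspidal on $\mathrm{GL}_{d_i}$ and unramified at all primes, and $\sum d_im_i=n$.

A block with $(d_i,m_i)=(1,n)$ gives the constants. A block with $(d_i,m_i)=(1,n-1)$ gives the wave packets of the series $\sum_{v\ \mathrm{primitive}}F_s(v)$, with $F_s$ even and homogeneous of degree $-s$, on the line $\operatorname{Re}s=n/2$. The only pole of these series in $\operatorname{Re}s\ge n/2$ is $s=n$. Mellin inversion therefore shows that these wave packets span $\mathcal L_1$.

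Let $\pi$ be the archimedean component of any other member. It is a subquotient of a representation induced from a tempered one twisted by a real exponent $\alpha\in\mathbb R^n$. Generic unitary representations of $\mathrm{GL}_{d_i}(\mathbb R)$ have exponents in $(-\frac12,\frac12)$ [V]. So the coordinates of $\alpha$ have absolute value at most $(m_i-1)/2$ if $d_i=1$, and at most $m_i/2$ otherwise. Since $\lfloor n/2\rfloor\le n-3$, all are bounded by $(n-3)/2$.

The $\mathrm{O}(n)$-finite coefficients of $\pi$ are dominated by the spherical function of parameter $\alpha$. At $\exp t$ they are therefore (see [K, Ch. VII])
$$\ll(1+|t|)^C\exp\Big(\tfrac{n-3}2\sum_i|t_i|-\tfrac12\sum_{i<j}|t_i-t_j|\Big).$$
Embed $\mathrm{SL}_3(\mathbb R)$ in the coordinates $1,2,n$. For $t$ in its Cartan subalgebra, the exponent above equals $-(\max t_i-\min t_i)$. Thus these coefficients lie in $L^{2+\varepsilon}(\mathrm{SL}_3(\mathbb R))$ for every $\varepsilon>0$. By [CHH], $\pi$, and hence $\mathcal L_2$, is tempered on $\mathrm{SL}_3(\mathbb R)$. Also by [CHH], its coefficients there are bounded by the Harish-Chandra function times $\mathrm{SO}(3)$-Sobolev norms.

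Finally, write $a=a'a''$ with $a'\in \mathrm{SL}_3(\mathbb R)$ and $a''$ centralizing $\mathrm{SL}_3(\mathbb R)$. Translation by $a''$ preserves these norms, and the proposition follows. ∎

### 2.4. Reduction theory

Let $r\le n/2$ be the Witt index of $Q$ over $\mathbb Q$. For integers $t_1\ge\dots\ge t_r\ge0$, put
$$\Sigma(t)=\sum t_i,\qquad\rho(t)=\sum(n-2i)\,t_i.$$
The form $\rho$ is the sum of the positive $\mathbb Q$-roots of $H$, counted with multiplicity.

Covering $[H]$ by finitely many Siegel sets [B], we obtain a measurable map $x\mapsto t(x)$ with two properties.

1. The successive minima of $x$, and those of $x^*$, are comparable to $e^{-t_1},\dots,e^{-t_r},1,\dots,1,e^{t_r},\dots,e^{t_1}$.
2. The fibre over $t$ has measure $O(e^{-\rho(t)})$.

If $r=n/2$, the last torus coordinate has either sign, and $t_r$ records its absolute value.

Put $z(x)=e^{t_1}$, with $z=1$ if $r=0$. Since $n/2<n-2$, the function $z^{n/2}$ is integrable on $[H]$. By (1),
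$$\#\{0\neq v\in x:|v|\le Y\}\ll(Yz)^{n/2}\max(1,Y)^{n/2},\tag{2.4}$$
and the same holds for $x^*$.

**Lemma 2.3.** *For $\beta\in C_c^\infty(G)$ and $x\in\mathcal X$, let $\beta_x$ be the density of the image of $\beta(g)\,dg$ under $g\mapsto xg$. Then, for some $m=m(n)$,*
$$\mathcal S(\beta_x)\ll\|\beta\|_{C^m}\prod_{i<j}(\ell_j/\ell_i)^{1/2}.$$
*The product is $O(\ell_1^{-C})$. For $x\in[H]$ it is comparable to $e^{\rho(t)+\Sigma(t)}$.*

*Proof.* The multiplicity of $g\mapsto xg$ on $\operatorname{supp}\beta$ is at most the number of automorphisms of $x$ of bounded norm. Such an automorphism has $O(\prod_{i<j}\ell_j/\ell_i)$ possible values on the $j$-th vector of a reduced basis. This gives the first bound. The other two follow from $\prod\ell_i\asymp1$ and from (1). ∎

### 2.5. The closed orbit

Let $\varrho$ be the Leray measure on the cone $\{\xi\neq0:Q^{-1}[\xi]=0\}$. When the cone is nonempty, $H$ acts transitively on it by $\xi\mapsto\xi (h^t)^{-1}$. Averaging the counting measure of the isotropic vectors of $x^*$ over $[H]$ gives an invariant measure on the cone, which is locally finite by (2.4). Hence
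$$\int_{[H]}\ \sum_{0\ne\xi\in x^*,\ Q^{-1}[\xi]=0}f(\xi)\,dx=\kappa_Q\int f\,d\varrho\tag{2.5}$$
for a constant $\kappa_Q$. By Meyer's theorem, $\kappa_Q>0$ if $Q$ is indefinite. We put $\kappa_Q=0$ if $Q$ is definite.

For $F\in C_c^\infty(\mathbb R^n\smallsetminus0)$, define $\mathcal C(F)=\kappa_Q\int\widehat F\,d\varrho$. Then $\mathcal C$ is $H$-invariant, and $\mathcal C(\chi_R)=R^2\,\mathcal C(\chi)\ll R^2\|\chi\|$. By dyadic decomposition it extends to all $F$ with $[F]_1+[F]_3<\infty$.

For $A=g^{-1}\cdot Q$, put $\mathcal C_A(F)=\mathcal C(F(\cdot\,g))$. Write $\varrho=\int_{\mathbb R}e(yQ^{-1}[\xi])\,dy$, take the Fourier transform of the Gaussian, and substitute $u=1/(4y)$. For $F\in C_c^\infty(\mathbb R^n\smallsetminus0)$ this gives
$$\mathcal C_A(F)=\kappa_Q|D|^{1/2}\int_{\mathbb R}\omega(u)\int F(v)\,e(-uA[v])\,dv\,du.\tag{2.6}$$

### 2.6. Some archimedean estimates

The next lemma will be proved in the Appendix.

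**Lemma 2.4.**

1. *We have $\int_{\tau(A)\le Y}\Delta(A)^{3/2}\,d\nu_D(A)\ll Y^{2d}$.*
2. *The limit $\nu_0$ exists, and $\nu_\lambda(w)=\nu_0(w)+O_\varepsilon(|\lambda|^{1/2-\varepsilon})$.*
3. *For $|\lambda|\le1$, including $\lambda=0$, the function $h_{w,\lambda}$ is well defined and smooth. For every $j$, we have $h_{w,\lambda}-h_w=O_j(|\lambda|^c)$ in $C^j(S^{n-1})$.*

## 3. The strategy of the proof

### 3.1. The first step

For $\phi\in C_c^\infty(\mathcal X)$ and $A=g^{-1}\cdot Q$, define the period integral
$$\mathcal P(\phi,A)=\int_{[H]}\phi(xg)\,dx.$$
Our goal is the following equidistribution theorem with a second term.

**Theorem 3.1.** *There are $m$ and $\delta>0$, depending only on $n$, such that for $\phi$ supported in a fixed compact set,*
$$\mathcal P(\phi,A)=\int_{\mathcal X}\phi+\frac{\mathcal C_A(F_\phi)}{\zeta(2)}+O\big(\|\phi\|_{C^m}\,\Delta^{3/2}\,\tau^{2-n-\delta}\big).$$

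**Proposition 3.2.** *Theorem 3.1 implies Theorem 1.1.*

*Proof.* Let $\eta=T^{-\varepsilon}$ with $\varepsilon$ small, and let $\phi$ be the periodization of $\psi_\eta$. Near the identity, every derivative of $g\mapsto\sum_{A\in\Gamma\cdot Q}w(g^{-1}\cdot A/T)$ is $O(T^{n^2})$. Taking $M>n^2/\varepsilon$ in (2.2) and unfolding, we get
$$N_Q(w,T)=\mathfrak m_Q\int w(A/T)\,\mathcal P(\phi,A)\,d\nu_D(A)+O(1).$$
Insert Theorem 3.1 and put $\lambda=D/T^n$.

On the support of the integrand, $\tau\ll T^{1/2}$. By Lemma 2.4(1), applied to dyadic ranges of $\tau$, the error term contributes $O(\eta^{-\dim G-m}T^{d+1-n/2-\delta/2})$. This is acceptable if $\varepsilon$ is small in terms of $n$.

The constant term contributes $\mathfrak m_QT^d\nu_\lambda(w)$. By Lemma 2.4(2), this equals $\mathfrak m_QT^d\nu_0(w)+O(T^{d-n/2+1/2})$.

For the middle term, apply (2.6) to the dyadic pieces of $F_\phi$, substitute $A=TB$, and replace $u$ by $u/T$. The interchange of the $u$- and $v$-integrals is justified by (A.1) in the Appendix. We obtain
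$$\frac{\mathfrak m_Q\kappa_Q|D|^{1/2}}{\zeta(2)}\,T^{d+1-n/2}\int F_\phi\,h_{w,\lambda}.$$
The last integral converges absolutely by Lemma 2.1. That lemma, applied to the pieces of $h_{w,\lambda}$, together with (2.2) and Lemma 2.4(3), gives
$$\int F_\phi\,h_{w,\lambda}=\frac{\zeta(n)}2\int_{\mathcal X}\phi\cdot Sh_{w,\lambda}=\frac{\zeta(n)}2\,Z(h_w)+O\big(\eta+|\lambda|^c\big).$$
This proves the proposition. ∎

### 3.2. Thickening the period

We turn to Theorem 3.1. Fix $A$ and $g$ as in (2.1). We may assume that $\tau$ is large, since all terms are $O(\|\phi\|_{C^m})$ when $\tau$ is bounded.

We choose $\varepsilon$ small in terms of $n$, then $M$ large in terms of $\varepsilon$, and then $m$ large in terms of $M$. Assume $\|\phi\|_{C^m}\le1$, and put $\beta=\psi_{\tau^{-\varepsilon}}$. We write $X\lessapprox Y$ for $X\ll\tau^{C\varepsilon}Y$. The exponent $C$ does not depend on $\varepsilon$ or $M$.

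**Lemma 3.3.** *Let $u\in C^\infty(H\backslash G)$. Suppose that its right derivatives of order at most $M$ are $O(\tau^C)$ on $g\Omega$, for a fixed compact neighbourhood $\Omega$ of $1$. Then*
$$\int\beta(g')\,u(g'g)\,dg'=u(g)+O(\tau^{-n}).$$

*Proof.* Since $g_0^{-1}\cdot Q$ is diagonal, each $g'$ near $1$ factors smoothly as $h\,g_0bg_0^{-1}$, with $h\in H$ and $b$ lower triangular. Then
$$u(g'g)=u\big(g\cdot k^{-1}(aba^{-1})k\big).$$
Conjugation by $a$ does not increase the entries of a lower triangular matrix. Hence $g'\mapsto u(g'g)$ has $C^M$-norm $O(\tau^C)$ near $1$, and (2.2) applies. ∎

Write $\phi=\phi_0+\phi_1+\phi_2$, where $\phi_0=\int\phi$, $\phi_1=SF_\phi$ and $\phi_2\in\mathcal L_2$. Put
$$\Phi_i(x)=\int\beta(g')\,\phi_i(xg'g)\,dg',\qquad F^{\beta,g}(v)=\int\beta(g')\,F(vg'g)\,dg'.$$
Thus $\Phi_1=S(F_\phi^{\beta,g})$.

Lemma 3.3 applies to $u(g)=\int_{[H]}\phi(xg)\,dx$. It also applies to $u(g)=\mathcal C(F_\phi(\cdot\,g))$, because right derivatives fall on $\phi$ and $\|g^{\pm1}\|\ll\tau^{n}$. We get
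$$\mathcal P(\phi,A)=\phi_0+\int_{[H]}(\Phi_1+\Phi_2)+O(\tau^{-n}),\qquad\mathcal C(F_\phi^{\beta,g})=\mathcal C_A(F_\phi)+O(\tau^{-n}).$$
Theorem 3.1 therefore follows from the next two propositions, on taking $\varepsilon$ small.

**Proposition 3.4.** *For $x\in[H]$ we have $\Phi_1(x)\lessapprox\Delta\,(z(x)/\tau)^{n/2}$. Moreover,*
$$\int_{[H]}\Phi_1-\zeta(2)^{-1}\,\mathcal C(F_\phi^{\beta,g})\lessapprox\Delta\,\tau^{3/2-n}.$$

**Proposition 3.5.** *We have $\int_{[H]}|\Phi_2|\lessapprox\Delta^{3/2}\,\tau^{2-n-c}$.*

## 4. The period of the Eisenstein part

### 4.1. Two lemmas

**Lemma 4.1.** *For all $R>0$ and $x\in[H]$, we have $S\chi_R(x)\ll\|\chi\|\,(Rz(x))^{n/2}$. Moreover,*
$$\int_{[H]}S\chi_R=\zeta(2)^{-1}\,\mathcal C(\chi_R)+O\big(\|\chi\|\min(R^2,R)\big).$$

*Proof.* Assume $\|\chi\|=1$, so that $\widehat\chi(\xi)\ll(1+|\xi|)^{-2n}$. We claim that
$$S_0\chi_R(x)\ll(Rz)^{n/2},\qquad\int_{[H]}S_0\chi_R=R^2\,\mathcal C(\chi)+O(\min(R^2,1)).\tag{4.1}$$

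Let $R\le1$. The first bound follows from (2.4). The second follows from the first, since $n/2\ge2$ and $z^{n/2}$ is integrable.

Let $R\ge1$. The first bound follows from the Poisson formula in (2.3) and from (2.4) for $x^*$. For the second, split the Poisson sum according to whether $\xi$ is isotropic. By (2.5), the isotropic vectors contribute exactly $R^2\,\mathcal C(\chi)$ to the period. Every other $\xi\in x^*$ has $|Q^{-1}[\xi]|\ge1/|D|$, and hence $|\xi|\gg1$. By (2.4), these vectors contribute $O(R^{-n}z^{n/2})$ at each $x$.

This proves (4.1). The lemma follows from the Möbius formula in (2.3). ∎

**Lemma 4.2.** *Let $1<\sigma<n$, and let $F$ be measurable with $|F(v)|\le|v|^{-\sigma}$. For every $\beta\in C_c^\infty(G)$ with support in a fixed compact set, and every $g$ as in (2.1),*
$$[F^{\beta,g}]_\sigma\ll_\sigma\|\beta\|_{C^{2n}}\,\Delta\,\tau^{\sigma-n}.$$

*Proof.* Derivatives in $v$ can be moved onto $\beta$. For a unit vector $v$, the image of Haar measure on $\operatorname{supp}\beta$ under $g'\mapsto vg'g_0$ is dominated by Lebesgue measure on a fixed annulus. So it suffices to bound
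$$\int_{S^{n-1}}|\theta a^{-1}|^{-\sigma}\,d\theta=\int_{S^{n-1}}|\theta a|^{\sigma-n}\,d\theta.$$
The equality comes from the substitution $\theta\mapsto\theta a/|\theta a|$, whose Jacobian is $|\theta a|^{-n}$.

Now $|\theta a|\ge\prod_{i<n}|\theta_ia_i|^{1/(n-1)}$, and $(n-\sigma)/(n-1)<1$. Hence the integral is $O(a_n^{(n-\sigma)/(n-1)})$. Since $a_n=\tau^{1-n}\Delta$, the lemma follows. ∎

### 4.2. The proof of Proposition 3.4

Summing Lemma 4.1 over the dyadic pieces of a function $F'$ gives, for $x\in[H]$,
$$SF'(x)\ll_\varepsilon z(x)^{n/2}\big([F']_{n/2-\varepsilon}+[F']_{n/2+\varepsilon}\big).\tag{4.2}$$
Take $F'=F_\phi^{\beta,g}$. Then (4.2) allows us to integrate piece by piece, and Lemma 4.1 gives
$$\int_{[H]}SF'-\zeta(2)^{-1}\,\mathcal C(F')\ll[F']_{3/2}.$$
By Lemmas 2.1 and 4.2, $[F']_\sigma\lessapprox\Delta\tau^{\sigma-n}$ for $1<\sigma\le n-1$. Both assertions follow. ∎

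## 5. The period of the remaining part

### 5.1. Three pointwise bounds

**Lemma 5.1.** *There is $\delta_1=\delta_1(n)>0$ such that, for $x\in[H]$ and $t=t(x)$,*

1. *$\Phi_2(x)\lessapprox\Delta\,\tau^{-n}e^{\rho(t)+\Sigma(t)}$;*
2. *$\Phi_2(x)\lessapprox\Delta\,\big(1+(z/\tau)^{n/2}\big)$;*
3. *$\Phi_2(x)\lessapprox\Delta^{3/2}\,\tau^{-\delta_1}$ if $z\le\tau^{5/6}$.*

*Proof.* We have $\Phi_2(x)=\langle R(g)\phi_2,\beta_x\rangle$ and $a_n/a_1=\Delta\tau^{-n}$. Projection to $\mathcal L_2$ does not increase Sobolev norms. So (1) follows from Proposition 2.2 and Lemma 2.3.

Next, put
$$\Psi=\Phi_1(x)+\Phi_2(x)=\int\beta(g')\,(\phi-\phi_0)(xg'g)\,dg'.$$
Clearly $\Psi\lessapprox1$, so (2) follows from Proposition 3.4.

For (3), assume $z\le\tau^{5/6}$. It suffices to prove
$$\Psi\lessapprox\Delta^C\tau^{-c}.\tag{5.1}$$
Indeed, by Proposition 3.4 a bound of the same form then holds for $\Phi_2(x)$. A weighted geometric mean with the bound $\Phi_2(x)\lessapprox\Delta$ from (2) gives (3).

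Put $\mathsf d(y)=\operatorname{diag}(y^{-1},\dots,y^{-1},y^{n-1})$. Then $a^{-1}=\mathsf d(\tau)b$ with $\|b^{\pm1}\|\le\Delta$. The function $f=R(bk)(\phi-\phi_0)$ has mean zero, and its derivatives of the bounded orders used below are $O(\Delta^C)$. We have
$$\Psi=\int\beta(g')\,f\big(xg'g_0\,\mathsf d(\tau)\big)\,dg'.$$

Write $\tau=\tau_1\tau_2$ with $\tau_1=\tau^{5/6}$. Let $U=\{1+\sum_{i<n}u_iE_{in}\}$, and fix a bump function $\gamma$ on $U$ of integral $1$. For $u\in\operatorname{supp}\gamma$, the element $\mathsf d(\tau_1)u\,\mathsf d(\tau_1)^{-1}$ lies within $O(\tau_1^{-n})$ of $1$. Translate $g'g_0$ on the right by this element and average over $u$. Up to an error $\lessapprox\tau_1^{-n}$, this gives
$$\Psi=\int\beta(g')\,I\big(xg'g_0\,\mathsf d(\tau_1)\big)\,dg',\qquad I(y)=\int_U\gamma(u)\,f\big(yu\,\mathsf d(\tau_2)\big)\,du.$$

Let $0<\theta<1$. Thicken $\gamma$ by a bump of width $\theta$ in the opposite parabolic subgroup, which is not expanded by right translation by $\mathsf d(\tau_2)$. This changes $I(y)$ by $O(\Delta^C\theta)$ and turns it into a matrix coefficient of $f$. Such coefficients decay polynomially, because $G$ has property (T). By Lemma 2.3,
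$$I(y)\ll\Delta^C\big(\theta+\theta^{-C}\tau_2^{-c}\big)\qquad\text{if }\ell_1(y)\ge\theta.$$

It remains to bound the measure of the $g'\in\operatorname{supp}\beta$ for which $xg'g_0\,\mathsf d(\tau_1)$ has a primitive vector shorter than $\theta$. Let $F$ be the indicator function of the ball of radius $\theta$, so that $F(v)\le\theta^\sigma|v|^{-\sigma}$. Let $\beta_0\ge0$ be a fixed bump function which is at least $1$ on $\operatorname{supp}\beta$, and put $F'=F^{\beta_0,\,g_0\mathsf d(\tau_1)}$. By (4.2) and Lemma 4.2, the measure is at most
$$SF'(x)+\zeta(n)^{-1}\int F'\ \lessapprox\ \theta\,(z/\tau_1)^{n/2}+\theta^n\ \ll\ \theta.$$
On this set we use $I\ll1$.

Altogether, $\Psi\lessapprox\Delta^C(\tau_1^{-n}+\theta+\theta^{-C}\tau_2^{-c})$. Taking $\theta$ to be a small negative power of $\tau$ proves (5.1). ∎

### 5.2. The proof of Proposition 3.5

Apply Chebyshev's sum inequality to the indices $1,\dots,r$, and then to $2,\dots,r$. Since $r\le n/2$, this gives
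$$\rho(t)\ge\big(\tfrac n2-1\big)\Sigma(t),\qquad\rho(t)\ge\tfrac n2\,t_1+\big(\tfrac n2-2\big)\Sigma(t).\tag{5.2}$$
Put $L=\log\tau$ and $\delta_2=\min(\delta_1,\frac1{12})/(2n)$. The fibre over $t$ has measure $O(e^{-\rho(t)})$. We bound its contribution to $\Delta^{-3/2}\int|\Phi_2|$ in three cases.

*Case 1: $\Sigma\le(2-\delta_2)L$.* By Lemma 5.1(1), the contribution is $\lessapprox\tau^{-n}e^{\Sigma}\le\tau^{2-n-\delta_2}$.

*Case 2: $\Sigma>(2-\delta_2)L$ and $t_1\le\frac56L$.* By Lemma 5.1(3) and the first inequality in (5.2), it is
$$\lessapprox\tau^{-\delta_1}e^{-(n/2-1)\Sigma}\le\tau^{2-n-\delta_1/2}.$$

Each of these two cases contains $O(L^r)$ values of $t$.

*Case 3: $\Sigma>(2-\delta_2)L$ and $t_1>\frac56L$.* By Lemma 5.1(2) and the second inequality in (5.2), it is
$$\lessapprox\exp\Big(-\tfrac n2\min(t_1,L)-\big(\tfrac n2-2\big)\Sigma\Big)\le\tau^{-25/12}\,e^{-(n/2-2)\Sigma}.$$
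Since $n\ge5$, the sum over $t$ converges. It is $\lessapprox\tau^{-25/12-(n-4)+n\delta_2/2}\le\tau^{2-n-1/24}$.

This proves Proposition 3.5, and hence Theorems 3.1 and 1.1. ∎

## 6. The nonvanishing of the second term

**Lemma 6.1.** *Let $h\neq0$ be smooth, even and homogeneous of degree $2-n$. Then $Sh\not\equiv0$.*

*Proof.* Choose an even $\chi$ with $\int h\overline\chi\neq0$. Let $h^{(R)}$ be the dyadic pieces of $h$. For $R\ge1$ we have $\|Sh^{(R)}\|_2\ll R^{2-n/2}$. For $R\le1$, Rogers' formula applied to $|h^{(R)}|$ and $|\chi|$ gives $\int|Sh^{(R)}|\,|S\chi|\ll R^2$. Both bounds are summable, so we may integrate piece by piece:
$$\int_{\mathcal X} Sh\cdot\overline{S\chi}=\frac2{\zeta(n)}\int h\overline\chi\neq0.\qquad∎$$

*Proof of Theorem 1.2.* Let $Q$ be indefinite. Choose an indefinite matrix $B_0$ of rank $n-1$ and of signature $(p-1,q)$ or $(p,q-1)$. Choose $v\notin\ker B_0$ with $B_0[v]=0$.

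Near $B_0$, the measure $\nu_0$ is a smooth positive measure on the hypersurface $\det=0$, and $B\mapsto B[v]$ is a submersion on that hypersurface. So every test function $W$ supported near $0\in\mathbb R$ is the density of the image of $w\,d\nu_0$, for some $w$ supported near $B_0$. For such $w$ we have $h_w(v)=\int\omega\,\widehat W$. Since $\omega$ is nonzero and homogeneous, we can choose $W$ so that $h_w(v)\ne0$.

By Lemma 6.1, $Sh_w(x_0g)\neq0$ for some $g\in G$. Put $w'(B)=w(g^{-1}\cdot B)$. Then $h_{w'}=h_w(\cdot\,g)$, so $Z(h_{w'})\neq0$. As $\kappa_Q>0$, this proves the first assertion.

Every $D\neq0$ is the determinant of an indefinite integral diagonal matrix $Q$. Take $w'$ as above. All matrices in its support whose determinant has the sign of $D$ have signature $(p,q)$. Hence only classes of that signature contribute to $c_1(w')$, and each contributes a positive multiple of $Z(h_{w'})$. Thus $c_1(w')\neq0$. ∎

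## Appendix A. The proof of Lemma 2.4

(1) In terms of the eigenvalues $y_i=\pm|D|^{1/n}a_i^2$, the measure $\nu_D$ is a multiple of $\prod_{i<j}|y_i-y_j|\prod_{i<n}dy_i/|y_i|$. So the integral is
$$\ll\prod_{i<n}\int_0^Y(Y/a_i)^{3/2}\,a_i^{2(n-i)}\,\frac{da_i}{a_i}\ll Y^{2d}.$$

(2) Let $V_{p,q}$ be the open set of matrices of signature $(p,q)$. The Mellin transform of $|\lambda|\mapsto\nu_\lambda(w)$ is $\int_{V_{p,q}}w\,|\det B|^{s-1}dB$. By Cayley's identity and integration by parts for large $\operatorname{Re}s$, it equals
$$\pm\frac1{s(s+\frac12)\cdots(s+\frac{n-1}2)}\int_{V_{p,q}}\big(\det(\partial)w\big)\,|\det B|^s\,dB.$$
The function $|\det B|^s$ is locally integrable for $\operatorname{Re}s>-1$. So we may apply Mellin inversion and move the contour to $\operatorname{Re}s=-\frac12+\varepsilon$, crossing only the simple pole at $0$. This proves (2), with implied constant $O(\|w\|_{C^n})$.

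(3) We claim that, uniformly in $\lambda$ and in unit vectors $v$,
$$\int w(B)\,e(-uB[v])\,d\nu_\lambda(B)\ll(1+|u|)^{-(n-1)/2}.\tag{A.1}$$
By rotation we may take $v=(1,0,\dots,0)$, and by (2) we may take $\lambda\neq0$. Write $B=\begin{pmatrix}y&b\\b^t&B'\end{pmatrix}$. Then
$$y=B'^{-1}[b]+\lambda/\det B',\qquad d\nu_\lambda=db\,dB'/|\det B'|,$$
and $B'$ ranges over the matrices of signature $(p-1,q)$ or $(p,q-1)$.

Expand $w=\int w_{u'}(b,B')\,e(u'y)\,du'$, where $w_{u'}$ decays rapidly in $u'$. Put $u''=u-u'$. By Parseval's formula and the Fourier transform of the Gaussian, the $b$-integral is
$$\ll(1+|u'|)^{-n}\min\big(1,\ |\det B'|^{1/2}\,|u''|^{-(n-1)/2}\big).$$
The minimum is also at most $|\det B'|^{1/(2n-2)}|u''|^{-1/2}$. Integrating against $dB'/|\det B'|$ over a bounded set gives
$$\ll(1+|u'|)^{-n}\min\big(|u''|^{-1/2},\,|u''|^{-(n-1)/2}\big).$$
Integration over $u'$ now proves (A.1).

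By (A.1), the $u$-integrand in $h_{w,\lambda}(v)$ is $O((1+|u|)^{-3/2})$. By (2), applied to $w(B)e(-uB[v])$, it differs from its value at $\lambda=0$ by $O((1+|u|)^{C}|\lambda|^{1/3})$. Splitting the integral at a small negative power of $|\lambda|$ gives $h_{w,\lambda}-h_w\ll|\lambda|^c$ on the sphere.

These bounds depend on finitely many derivatives of $w$, and $w\mapsto h_{w,\lambda}$ is $G$-equivariant. Applying them to derivatives of $w$ along $G$ gives smoothness and the bounds in $C^j$. ∎
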